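\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.25in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\BF}{\mathbb F}
\newcommand{\BP}{\mathbb P}
\newcommand{\CO}{\mathcal O}
\newcommand{\CE}{\mathcal E}
\newcommand{\CG}{\mathcal G}
\newcommand{\CK}{\mathcal K}
\newcommand{\CM}{\mathcal M}
\newcommand{\CP}{\mathcal P}
\newcommand{\CT}{\mathcal T}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\title{Weil's bound without the genus on Drinfeld modular towers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We estimate additive and multiplicative character sums on curves of large genus over a fixed finite field, where Weil's bound is trivial. For $Q=q^n$ with $n\ge3$, we consider an asymptotically good tower of Drinfeld modular curves over $\BF_Q$. We show that for every non-constant function $f$ on any curve of the tower, either all terms of the sum $\sum_P\chi(f(P))$ are equal, or its absolute value is at most $(q+25)\deg(f)\sqrt Q$. As an application, we obtain traces of algebraic geometry codes with positive rate and arbitrarily small bias.
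\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $C$ be a smooth projective geometrically irreducible curve of genus $g$ over a finite field $\BF_Q$ of characteristic $p$, and let $S\subset C(\BF_Q)$. Let $f\in\BF_Q(C)$ be a non-constant function, and let $\chi$ be a non-trivial character of $\BF_Q^\times$ or of $\BF_Q$. This paper is concerned with the sum
\begin{equation}
\Sigma(\chi,f)=\sum_{P\in S_f}\chi(f(P)),
\end{equation}
where $S_f$ is the set of $P\in S$ for which the summand is defined. To $(\chi,f)$ is attached a cyclic covering of $C$. It is given by $t^\ell=f$ if $\chi$ is multiplicative of order $\ell$, and by $t^p-t=cf$ if $\chi(z)=\exp(2\pi i\Tr(cz)/p)$. If this covering is geometrically non-trivial and $S=C(\BF_Q)$, Weil's Riemann hypothesis gives
\begin{equation}\label{weil}
|\Sigma(\chi,f)|\le(2g-2+2\deg f)\sqrt Q,
\end{equation}
comp.~\cite{Bo}.

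In coding theory one fixes $Q$ and lets $C$ run through an \emph{asymptotically good} tower, i.e., one in which $g\to\infty$ and $\#C(\BF_Q)/g$ stays bounded away from zero. Then \eqref{weil} says nothing, whatever $f$ is. Indeed, by the Drinfeld--Vl\u adu\c t bound \cite{DV}, the term $2g\sqrt Q$ eventually exceeds the number of summands. The problem of proving cancellation on such curves was raised by Kopparty, Ta-Shma and Yakirevitch \cite{KTY1,KTY2}, with a view to the distance of traces of algebraic geometry codes. They treat the Hermitian curve and the first levels of the Hermitian tower by Stepanov's method. Cohen, Doron, Goldgraber and Manket \cite{CDGM} obtain cancellation for $\deg f=o(g)$, under hypotheses on $C$ and on $f$. We refer to \cite[\S2.2]{CDGM} for earlier work of Vl\u adu\c t.

We show that on certain asymptotically good towers the genus can be removed from \eqref{weil} altogether, for all functions $f$. To our knowledge, no bound of this form was known on any asymptotically good tower.

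\smallskip

We first describe the curves. Let $Q=q^n$ with $n\ge3$. For $m\ge2$, let $C_m^\circ$ be a connected component of the moduli curve of Drinfeld $\BF_q[T]$-modules of the form
\[
\phi_T=a_{n-1}\tau^{n-1}+a_n\tau^n,
\]
with full level $(T-1)^m$-structure. Let $C_m$ be its smooth compactification. It has an $\BF_Q$-structure for which the rational points of $C_m^\circ$ are exactly the supersingular points, see Section~\ref{ss:curve}. We put
\[
S=C^\circ_m(\BF_Q),\qquad N=\#S,\qquad w=\frac{N}{q^{n-1}-1}.
\]
Fewer than $w$ points of $C_m$ lie outside $C_m^\circ$. The curves $C_m$ form a tower with
\begin{equation}\label{limit}
\liminf_{m\to\infty}\frac Ng\ \ge\ 2\Big(\frac1{q-1}+\frac1{q^{n-1}-1}\Big)^{-1}.
\end{equation}
Towers of this kind and the bound \eqref{limit} are due to Bassa, Beelen, Garcia and Stichtenoth \cite{BBGS}. The versions with full level structure were studied by Gekeler \cite{Ge}.

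We call $(\chi,f)$ \emph{exceptional} if $\chi(f(P))$ is independent of $P\in S_f$ and the attached covering is unramified over $C^\circ_m$.

\begin{theorem}[comp.~Theorems~\ref{thm-surface} and~\ref{thm-extend}]\label{Main1}
Let $f\in\BF_Q(C_m)$ be non-constant, and let $\chi$ be a non-trivial additive or multiplicative character of $\BF_Q$. If $(\chi,f)$ is not exceptional, then
\[
|\Sigma(\chi,f)|\ \le\ (24\deg f+w)\sqrt Q\ \le\ (q+25)\deg(f)\sqrt Q .
\]
\end{theorem}

In particular, the bound holds as soon as $f$ has a pole in $C_m^\circ$ whose order is not divisible by the order of $\chi$. Taking $q=p$, we obtain a tower over every finite field other than $\BF_p$ and $\BF_{p^2}$, with a constant that depends only on $p$.

The bound is non-trivial only for degrees far below the genus, where the Riemann--Roch theorem does not provide functions. The next result shows that there are nevertheless many of them. Put
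\[
c(q,n)=(2n+1)^{2-n}\prod_{i=1}^{n-1}(q^i-1)^{-1}.
\]

\begin{theorem}[comp.~Proposition~\ref{prop-forms}]\label{Main2}
There is an effective $\BF_Q$-rational divisor $D_m$ on $C_m$ with $\deg D_m=2nw$ and $\dim L(D_m)\ge c(q,n)N$.
\end{theorem}

The two theorems have the following consequence. The \emph{bias} of a word $(z_P)$ over $\BF_p$ is the largest absolute value of the mean of $\varepsilon(z_P)$, for $\varepsilon$ a non-trivial character of $\BF_p$.

\begin{corollary}\label{Main3}
Assume that $\eta=100n\sqrt Q/(q^{n-1}-1)$ is less than $1$. Then the trace code
\[
\big\{(\Tr f(P))_{P\in S\setminus\operatorname{supp}D_m}\mid f\in L(D_m)\big\}
\]
has length greater than $N/2$ and rate at least $c(q,n)$, and each of its non-constant words has bias at most $\eta$.
\end{corollary}

For fixed $q$ we have $\eta=O(Q^{-1/2}\log Q)$. Taking $q=2$, we obtain asymptotically good binary trace codes with relative distance as close to $1/2$ as we wish. Their rate is much smaller than the Gilbert--Varshamov rate, which is of order $\eta^2$. Our method gives nothing for $n=2$, where $w\sqrt Q>N$.

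\smallskip

The proof of Theorem~\ref{Main1} uses that $C_m$ is an ample divisor on a modular surface $Z$. A Hecke correspondence of $Z$ at the characteristic contains two curves, lying over the diagonal and over the graph of Frobenius of $C_m$, which cross at the points of $S$. This is the configuration in the proof of \eqref{weil} by the Hodge index theorem on $C\times C$, cf.~\cite{Gr}. There the genus enters through the self-intersection numbers of the two curves. On the Hecke correspondence these numbers are much smaller. This gives the bound for functions on $Z$, and we then show that a small $p$-power of every function of small degree on $C_m$ extends to $Z$.

The paper has three parts. The first part describes the modular varieties (Section~\ref{s:prelim}) and the correspondence (Section~\ref{s:hecke}). The second part treats character sums. Its two main results are stated in Section~\ref{s:results} and proved in Sections~\ref{s:surface} and~\ref{s:extend}, and Theorem~\ref{Main1} is deduced in Section~\ref{s:final1}. In the third part we construct modular forms of small weight (Section~\ref{s:forms}), and deduce Theorem~\ref{Main2} and Corollary~\ref{Main3} (Section~\ref{s:final2}).

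\smallskip

\noindent{\bf Notation:} We fix $q$, $n\ge3$ and $m\ge2$, and put $Q=q^n$ and $s=q^{n-1}$. All varieties are over an algebraic closure $k$ of $\BF_q$, and $\Tr$ is the trace from $\BF_Q$ to $\BF_p$. For a $k$-algebra $R$, we denote by $R\{\tau\}$ the ring of $\BF_q$-linear polynomials under composition, with $\tau(x)=x^q$. For $\alpha\in R\{\tau\}$, we write $\alpha^{(j)}$ for the result of raising its coefficients to the $j$-th power, so that $\tau\alpha=\alpha^{(q)}\tau$. The divisors of zeros and of poles of $f$ are $(f)_0$ and $(f)_\infty$.

\part{Background}

\section{Preliminaries}\label{s:prelim}

The material of this section is essentially known, comp.~\cite{BBGS,Ge} for the curves and \cite{Pi} for the compactification. We prove what we need in the form in which we use it.

\subsection{The modular varieties}\label{ss:var}
Let $V=(\BF_q[T]/(T-1)^m)^n$. Let $\phi=a_1\tau+\dots+a_n\tau^n\in R\{\tau\}$ with $a_n$ invertible. Letting $T$ act by $\phi$ defines a Drinfeld module of rank $n$ and characteristic $(T)$. The kernel of $(\phi-1)^m$ is finite \'etale over $R$, with geometric fibers isomorphic to $V$. A \emph{level structure} is an $\BF_q$-linear map $\iota\colon V\to R$ such that $\iota T=\phi\iota$ and such that $\iota(v)$ is invertible for $v\ne0$. The level structures form a finite \'etale $\Aut(V)$-torsor over $R$.

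For $1\le r\le n-1$, let $\CP_r=k[a_{n-r},\dots,a_n]$, and put $a_i=0$ for $i<n-r$. Let $\CM_r$ be the integral closure of $\CP_r$ in the coordinate ring of this torsor over $\CP_r[a_n^{-1}]$. It is graded by $\deg a_i=q^i-1$ and $\deg\iota(v)=-1$. Then
\[
X_r=\Proj\CM_r
\]
is a normal projective scheme of pure dimension $r$, finite over $\Proj\CP_r$. The group $\Aut(V)$ permutes its connected components transitively.

The linear coefficient of $(\phi-1)^m$ is $\pm1$. Hence the elements $E_v=1/\iota(v)$, which have degree one, lie in $\CM_r$. Moreover,
\begin{equation}\label{eis}
x-\phi(x)=x\prod_{v\ne0,\ Tv=v}(1-E_vx),
\end{equation}
so the $a_i$ are polynomials in the $E_v$. It follows that $\omega=\CO(1)$ is an ample line bundle on $X_r$, generated by the $E_v$. Since $q^i-1$ is prime to $p$, the subscheme $\{a_i=1\}$ of $\Spec\CM_r$ is an \'etale covering of the open set $\{a_i\ne0\}$ of $X_r$. We call it the \emph{chart $a_i=1$}.

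The open set $X_r^\circ=\{a_n\ne0\}$ parametrizes pairs $(\phi,\iota)$ up to $(\phi,\iota)\sim(c\phi c^{-1},c\iota)$. It is smooth, and $a_{n-r},\dots,a_{n-1}$ are \'etale coordinates on the chart $a_n=1$. For $r\ge2$, the zero scheme of $a_{n-r}$ in $X_r$ contains $X^\circ_{r-1}$ as a dense open subscheme. It is therefore generically reduced, with normalization $X_{r-1}$.

\subsection{The boundary}
Let $\partial$ be the reduced divisor $X_r\setminus X_r^\circ$, and let $b=(a_{n-r},\dots,a_{n-2})$. Every component of $\partial$ maps onto $\Proj k[a_{n-r},\dots,a_{n-1}]$, hence contains a point with $b=0$.

\begin{lemma}\label{lem-cusp}
At a point of the chart $a_{n-1}=1$ where $a_n=0$ and $b=0$, the completed local ring is of the form $k[[t,b]]$, and
\[
a_n=\mathrm{unit}\cdot t^{(q-1)s^m},\qquad \frac{\partial a_n}{\partial t}=\mathrm{unit}\cdot t^{qs^m-2}.
\]
\end{lemma}

\begin{proof}
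Let $\theta=\phi-1$. The ring in question is the normalization of $O_0=k[[a_n,b]]$ in the splitting field of $\theta^m$. Note that
\[
\theta(1/t)=a_nt^{-Q}+t^{-s}(1+\kappa(t)),\qquad\text{with }\kappa(t)\in t\,k[t,b].
\]
We construct finite extensions $O_i=k[[t_i,b]]=O_{i-1}[t_i]$ such that $a_n=\mathrm{unit}\cdot t_i^{(q-1)s^i}$, and such that the elements $x_i=1/t_i$ satisfy $\theta(x_i)=x_{i-1}$, where $x_0=0$.

For $i=1$ we put $a_n=-t_1^{Q-s}(1+\kappa(t_1))$. Given $O_i$, write $t=t_{i+1}$ and substitute $t_i=t^sy$. The equation $\theta(1/t)=1/t_i$ becomes
\[
y\,\big(1+\kappa(t)+a_nt^{s-Q}\big)=1 .
\]
Since $t_i^{Q-s}$ divides $a_n$, the term $a_nt^{s-Q}$ is a power series in $t$, $b$ and $y-1$ which is divisible by $t$. So there is a solution $y\in1+t\,k[[t,b]]$, and it defines $O_i\subset O_{i+1}$.

By Hensel's lemma, $\theta^m$ has $s^m$ roots in $O_0$, and these form an $\BF_q[T]$-module. Modulo this module, $x_m$ generates a module of order $q^m$, because $\theta^{m-1}(x_m)=x_1\notin O_0$. This accounts for all $Q^m$ roots. Hence $O_m$ is the required ring, and we take $t=t_m$.

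Differentiating $\theta(x_i)=x_{i-1}$ with respect to $t$ gives $x_i^Qa_n'-x_i'=x_{i-1}'$. Therefore
\[
-t^{-2}=x_m'=(x_m^Q-x_{m-1}^Q+\dots\pm x_1^Q)\,a_n' .
\]
As $x_i=\mathrm{unit}\cdot t^{-s^{m-i}}$, the sum in brackets is $\mathrm{unit}\cdot t^{-qs^m}$.
\end{proof}

By \eqref{eis} we have $a_n=\pm h^{q-1}$, where $h$ is a product of $(Q-1)/(q-1)$ of the $E_v$. The lemma shows that
\begin{equation}\label{divh}
\operatorname{div}(h)=s^m\partial .
\end{equation}

\begin{lemma}\label{lem-can}
The canonical sheaf of $X_r$ is $\omega^j(-2\partial)$, where $j=r+1+\sum_{i=1}^{n-r-1}q^i$.
\end{lemma}

\begin{proof}
Contract $da_{n-r}\wedge\dots\wedge da_n$ with the Euler vector field. This gives a rational $r$-form on $X_r$ with values in $\omega^{j_0}$, where $j_0=\sum_{i=n-r}^n(q^i-1)$. On the chart $a_i=1$ it is, up to sign, the wedge product of the $da_{i'}$ with $i'\ne i$. So it has no zeros or poles on $X_r^\circ$. By Lemma~\ref{lem-cusp} its divisor is $(qs^m-2)\partial=q\operatorname{div}(h)-2\partial$. Finally, $q\deg h-j_0=j$.
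\end{proof}

\subsection{The curve}\label{ss:curve}
The schemes $X_r$ are defined over $\BF_q$, with Frobenius morphism $\Fr(\phi,\iota)=(\phi^{(q)},\tau\iota)$. We twist the resulting $\BF_Q$-structure by the automorphism $\iota\mapsto\iota T^{-1}$, which has finite order. The Frobenius morphism of the twisted form is
\begin{equation}\label{frob}
F(\phi,\iota)=(\phi^{(Q)},\tau^n\iota T^{-1}).
\end{equation}
Rationality over $\BF_Q$ always refers to this form. The bundle $\omega$ is defined over $\BF_Q$, since the automorphism acts on the graded ring $\CM_r$.

Let $Z$ be a connected component of the surface $X_2$, and let $C\subset Z$ be the zero scheme of $a_{n-2}$. Let $Z^\circ$ and $C^\circ$ be the open parts where $a_n\ne0$. Put $w=\deg(\omega|_C)$.

\begin{proposition}\label{prop-curve}
\begin{enumerate}
\item The curve $C$ is smooth and irreducible, and lies in the smooth locus of $Z$. It is a component of $X_1$, and is stable under $F$.
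\item The set $S=C^\circ(\BF_Q)$ is the zero scheme of $a_{n-1}$ on $C$.
\item We have $N=(s-1)w$ and $C^2=(q^{n-2}-1)w$, and
\[
2g-2<(2+q+\dots+q^{n-2})\,w\le4C^2 .
\]
\end{enumerate}
\end{proposition}

\begin{proof}
The smoothness assertions follow from Lemma~\ref{lem-cusp}. Since $C$ is ample on $Z$, it is connected. The zero scheme of $a_{n-1}$ on $C$ is non-empty, reduced and contained in $C^\circ$. Its points have the form $(\tau^n,\iota)$, and these are fixed by $F$. Hence $F(C)=C$.

Conversely, if $(\phi,\iota)$ is fixed by $F$, then $c\tau^n\iota=\iota T=\phi\iota$ for some $c\in k^\times$. The polynomial $\phi-c\tau^n$ has degree at most $Q$ and has $Q^m$ roots, so it is zero. This proves (1) and (2).

The equalities in (3) follow from $\deg a_i=q^i-1$, and the strict inequality from Lemma~\ref{lem-can}. Finally, $2+q+\dots+q^{n-2}\le2q^{n-2}\le4(q^{n-2}-1)$.
\end{proof}

Choosing the components compatibly as $m$ varies, we obtain the tower $C_m$ of the introduction. By \eqref{divh}, the number of points of $C\setminus C^\circ$ is $w(Q-1)/((q-1)s^m)$. This number is less than $w$. It is also at least $1$, so $N\to\infty$ and hence $g\to\infty$. Now \eqref{limit} follows from (3).

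\subsection{Intersection numbers}\label{ss:int}
On a normal projective surface we use Mumford's rational intersection pairing on Weil divisors, cf.~\cite[II(b)]{Mu61}, \cite[Ex.~7.1.16, 8.3.11]{Fu}. It respects linear equivalence, agrees with the usual pairing if one divisor is Cartier, and satisfies the projection formula for finite surjective morphisms. The intersection number of two distinct prime divisors is at least the number of smooth points of the surface at which they meet. By the Hodge index theorem on a resolution, the pairing on a connected surface is negative semi-definite on the orthogonal complement of an ample class.

\section{The Hecke correspondence}\label{s:hecke}

On $Z$ we have $\phi=(a_n\tau^2+a_{n-1}\tau+a_{n-2})\tau^{n-2}$. We consider factorizations
\[
\phi=\alpha\lambda,\qquad\alpha=\alpha_1\tau+\alpha_0,\qquad\lambda=(\beta_1\tau+\beta_0)\tau^{n-2},
\]
up to $(\alpha,\lambda)\sim(\alpha c^{-1},c\lambda)$. They are parametrized by the solutions $y=\beta_0/\beta_1$ of
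\begin{equation}\label{heckeeq}
a_n\beta_0^{q+1}-a_{n-1}\beta_0\beta_1^q+a_{n-2}\beta_1^{q+1}=0 .
\end{equation}
Here $y$ is the coordinate on the $\BP^1$-bundle over $Z$ which completes the line bundle $\omega^{q^{n-2}-s}$. The three coefficients have no common zero, so \eqref{heckeeq} defines a finite flat covering of $Z$ of degree $q+1$. Let $\pi\colon Y\to Z$ be its normalization. After trivializing $\omega$ locally, a factorization on $Y$ is given by
\begin{align*}
\alpha&=a_n\tau+(a_{n-1}-a_ny^q),&\lambda&=(\tau+y)\tau^{n-2}&&\text{where }y\ne\infty,\\
\alpha&=(a_{n-1}-a_{n-2}y^{-1})\tau+a_{n-2},&\lambda&=(y^{-1}\tau+1)\tau^{n-2}&&\text{where }y\ne0.
\end{align*}
Let $A$ and $B$ be the effective Cartier divisors on $Y$ with local equations $\alpha_0$ and $\beta_0$. Since $a_{n-2}=\alpha_0\beta_0$, we have $\pi^*C=A+B$.

Over $Z^\circ$, exchanging the two factors defines a morphism to $X_2^\circ$,
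\[
\pi'(\alpha,\lambda,\iota)=(\lambda\alpha,\ \lambda\iota T^{-1}).
\]
Indeed, $\iota'=\lambda\iota T^{-1}$ satisfies $\alpha\iota'=\iota$, and so is a level structure for $\lambda\alpha$. At every point of $Y$, both $\alpha$ and $\lambda$ are non-zero, hence so is $\lambda\alpha$. Thus the coefficients of $\lambda\alpha$ define a morphism $Y\to\Proj\CP_2$. As $Y$ is normal and $X_2$ is finite over $\Proj\CP_2$, the morphism $\pi'$ extends to $Y$. We put
\[
\rho=\Fr\circ\,\pi'\colon Y\to X_2 .
\]
Since $k$ is perfect, \emph{the pullback under $\rho$ of any germ of a regular function is a $q$-th power.}

\begin{proposition}\label{prop-hecke}
\begin{enumerate}
\item Over $Z^\circ$, the surface $Y$ is smooth, and $\pi$ is \'etale outside $A$.
\item The divisors $A$ and $B$ are prime. The map $\pi\colon A\to C$ is purely inseparable of degree $q$, and $\pi\colon B\to C$ is an isomorphism over $C^\circ$.
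\item The curves $A$ and $B$ meet transversally in one point over each point of $S$, and nowhere else.
\item We have $\rho=\pi$ on $A$, and $\rho=F\circ\pi$ on $B$. The surface $Y$ is irreducible, and $\rho(Y)\subset Z$.
\item We have $A^2=-(q-1)w$ and $B^2=-(q-1)q^{n-2}w$.
\end{enumerate}
\end{proposition}

\begin{proof}
Over the chart $a_n=1$ we have $\alpha=\tau+x$ and $\lambda=(\tau+y)\tau^{n-2}$, so that
\[
(a_{n-1},a_{n-2})=(x+y^q,\ xy).
\]
Here $x,y$ are \'etale coordinates on the covering \eqref{heckeeq}. The Jacobian determinant of $\pi$ is $x$, and $A=\{x=0\}$, $B=\{y=0\}$. Since $\pi$ is finite, every component of $A$ or $B$ dominates $C$. This gives (1) and (2). It also gives (3), because $a_{n-1}=\alpha_1\beta_0^q+\alpha_0\beta_1$ vanishes on $A\cap B$.

On $A$ we have $\alpha=\tau$ and $\phi=\tau\lambda$. Hence
\[
\rho(\alpha,\lambda,\iota)=(\lambda^{(q)}\tau,\ \tau\lambda\iota T^{-1})=(\phi,\iota).
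\]
On $B$ we have $\lambda=\tau^{n-1}$ and $\lambda\alpha=\phi^{(s)}$. Hence $\rho(\alpha,\lambda,\iota)=F(\phi,\iota)$, by \eqref{frob}. Each component of the normal surface $Y$ contains $A$ or $B$, and these curves meet. This proves (4).

By the projection formula, $A^2+N=qC^2$ and $B^2+N=C^2$. Now (5) follows from Proposition~\ref{prop-curve}.
\end{proof}

\part{Character sums}

\section{Statement of results}\label{s:results}

Theorem~\ref{Main1} is a consequence of two results. The first concerns functions on the surface.

\begin{theorem}\label{thm-surface}
Let $f\in k(Z)$ be a unit at the generic point of $C$, and assume that its restriction $f_C$ is non-constant and defined over $\BF_Q$. Let $\delta=C\cdot(f)_\infty$. If $(\chi,f_C)$ is not exceptional, then
\[
|\Sigma(\chi,f_C)|\le(2\delta+w)\sqrt Q+4\delta .
\]
\end{theorem}

The second extends functions from the curve to the surface.

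\begin{theorem}\label{thm-extend}
Let $f\in k(C)$ have degree $d$ with $0<d\le C^2/8$. Then there are an integer $e\ge0$ and a function $\tilde f\in k(Z)$, a unit at the generic point of $C$, such that $\tilde f|_C=f^{p^e}$ and $C\cdot(\tilde f)_\infty\le7d$.
\end{theorem}

In characteristic zero, extension theorems of this type go back to Reid \cite{Re} and Serrano \cite{Se}. We use the vector bundle method, as in \cite{La}. The treatment of Frobenius pullbacks follows Shepherd-Barron \cite{SB}.

\section{Proof of Theorem~\ref{thm-surface}}\label{s:surface}

\subsection{Preparations}
If $\chi$ is multiplicative of order $\ell$, we put
\[
G=\mu_\ell,\qquad\nu(z)=z^{(Q-1)/\ell},\qquad u=\frac{\rho^*f}{\pi^*f},\qquad u'=\frac{\rho^*f}{(\pi^*f)^Q}.
\]
If $\chi$ is additive, we may multiply $f$ by a constant and assume that $\chi$ factors through $\Tr$. We then put $\ell=p$ and
\[
G=\BF_p,\qquad\nu(z)=z+z^p+\dots+z^{Q/p},\qquad u=\rho^*f-\pi^*f,\qquad u'=\rho^*f-(\pi^*f)^Q .
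\]
In both cases $\chi=\varepsilon\circ\nu$ for a faithful character $\varepsilon$ of $G$.

Consider the $G$-torsor over $k(Y)$ given by
\begin{equation}\label{torsor}
t^\ell=u,\qquad\text{resp.}\qquad t^p-t=u .
\end{equation}
Then $t'=t/\nu(\pi^*f)$, resp.~$t'=t-\nu(\pi^*f)$, satisfies the same equation with $u'$ in place of $u$. We have $f_C\circ F=f_C^Q$. By Proposition~\ref{prop-hecke}(4) it follows that
\begin{equation}\label{split}
u|_A=u'|_B=1,\qquad\text{resp.}\qquad u|_A=u'|_B=0 .
\end{equation}
We distinguish two cases, according to whether \eqref{torsor} is trivial or not.

\subsection{The case of a trivial torsor}
We show that in this case $(\chi,f_C)$ is exceptional. The link between Hecke invariance of a covering and its behavior at the supersingular points goes back to Ihara \cite{Ih}.

Let $\CT$ be the $G$-torsor $t^\ell=f$, resp.~$t^p-t=f$, over $k(Z)$. Let $R\subset Z^\circ$ be the union of the curves along which it ramifies. Then $C^\circ\not\subset R$. By purity of the branch locus, $\CT$ extends to a torsor over $Z^\circ\setminus R$. Our assumption says that $\pi^*\CT\cong\rho^*\CT$ over $k(Y)$.

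\smallskip

\emph{Claim: $R$ does not meet $C^\circ$.}

\smallskip

Suppose that $P\in R\cap C^\circ$, and let $\xi$ be a reduced local equation of $R$ at $P$. Let $\tilde P$ be the point of $A$ over $P$, so that $\pi(\tilde P)=\rho(\tilde P)=P$. Let $E$ be a component of $\operatorname{div}(\pi^*\xi)$ through $\tilde P$. Then $E\ne A$, so $\pi$ is \'etale at the generic point of $E$. Hence $E$ has multiplicity one, and $\pi^*\CT$ ramifies along $E$. Therefore $\rho^*\CT$ ramifies along $E$, which forces $\rho^*\xi$ to vanish on $E$.

Now $\rho^*\xi$ is a $q$-th power. It follows that $(\pi^*\xi)^q$ divides $\rho^*\xi$ in the regular local ring $\CO_{Y,\tilde P}$. But $\pi^*\xi$ and $\rho^*\xi$ have the same restriction to $A$, and this restriction is non-zero and vanishes at $\tilde P$. This contradiction proves the claim.

\smallskip

Thus $\CT$ restricts to a torsor $\CT_C$ over $C^\circ$, and the covering attached to $(\chi,f_C)$ is unramified there. It is defined over $\BF_Q$, so its Frobenius morphism gives an isomorphism $\Phi\colon\CT_C\to F^*\CT_C$.

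By normality, the isomorphism $\pi^*\CT\cong\rho^*\CT$ extends to a neighborhood of $\pi^{-1}(C^\circ)$. Along $A$, where $\rho=\pi$, it is given by an element $\gamma_0\in G$. Along $B$, where $\rho=F\circ\pi$, it is given by $\gamma_1\circ\Phi$ for some $\gamma_1\in G$. Comparing the two at the points of $A\cap B$, we see that $\Phi$ acts by the same element of $G$ on the fibers over all $P\in S$. For $P\in S_{f_C}$ this element is $\nu(f_C(P))$. Hence $(\chi,f_C)$ is exceptional.

\subsection{The case of a non-trivial torsor}
Let $\varpi\colon W\to Y$ be the normalization of $Y$ in \eqref{torsor}. The surface $W$ may be disconnected, but the stabilizer $H\subset G$ of its components is non-trivial. By \eqref{split}, the map $\varpi$ is \'etale and totally split over the generic points of $A$ and $B$. So
\[
\varpi^*A=\sum_{\gamma\in G}A_\gamma,\qquad\varpi^*B=\sum_{\gamma\in G}B_\gamma ,
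\]
where $t=\gamma$ on $A_\gamma$ and $t'=\gamma$ on $B_\gamma$. These curves map birationally to $A$, resp.~$B$. We extend the intersection pairing on $W$ to a hermitian form $\langle\,,\,\rangle$ on divisors with complex coefficients, and put
\[
\mathbf A=\sum_\gamma\varepsilon(\gamma)A_\gamma,\qquad\mathbf B=\sum_\gamma\varepsilon(\gamma)B_\gamma .
\]

All $A_\gamma$ have the same degree with respect to the ample bundle $\varpi^*\pi^*\omega$. Those on a given component of $W$ are indexed by a coset of $H$, and $\varepsilon$ is non-trivial on $H$. So $\mathbf A$ has degree zero on each component, and the same holds for $\mathbf B$. By Section~\ref{ss:int}, the form is negative semi-definite on the span of $\mathbf A$ and $\mathbf B$. Hence
\begin{equation}\label{CS}
|\langle\mathbf A,\mathbf B\rangle|^2\le\langle\mathbf A,\mathbf A\rangle\langle\mathbf B,\mathbf B\rangle .
\end{equation}

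\begin{lemma}\label{lem-AB}
We have $|\Sigma(\chi,f_C)-\ell^{-1}\langle\mathbf A,\mathbf B\rangle|\le4\delta$.
\end{lemma}

\begin{proof}
Call $P\in S$ \emph{good} if it lies on neither $(f)_0$ nor $(f)_\infty$. Good points lie in $S_{f_C}$, and at most $2\delta$ points of $S$ are not good.

Let $P$ be good. Then $\varpi$ is \'etale over the corresponding point of $A\cap B$, and the fiber consists of $\ell$ smooth points. Through each of them passes exactly one $A_\gamma$ and exactly one $B_{\gamma'}$. The relation between $t$ and $t'$ gives
\[
\varepsilon(\gamma)\overline{\varepsilon(\gamma')}=\varepsilon(\nu(f(P)))=\chi(f(P)).
\]
For each pair $(\gamma,\gamma')$, subtract from $A_\gamma\cdot B_{\gamma'}$ the number of intersection points found in this way. The remainders are non-negative. Their sum is at most $2\delta\ell$, since $\varpi^*A\cdot\varpi^*B=\ell N$. So $\ell^{-1}\langle\mathbf A,\mathbf B\rangle$ differs by at most $2\delta$ from the sum of $\chi(f(P))$ over the good points. The same is true of $\Sigma(\chi,f_C)$.
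\end{proof}

\begin{lemma}\label{lem-AA}
We have
\[
-\langle\mathbf A,\mathbf A\rangle\le\ell\,\big((q-1)w+2q\delta\big),\qquad
-\langle\mathbf B,\mathbf B\rangle\le\ell\,q^{n-2}\big((q-1)w+2q\delta\big).
\]
\end{lemma}

\begin{proof}
Let $D=(f)_0$ in the multiplicative case and $D=(f)_\infty$ in the additive case, so that $C\cdot D=\delta$. Near $A\cup B$ we have
\[
(u)_\infty\le\rho^*(f)_\infty+\pi^*D,\qquad(u')_\infty\le\rho^*(f)_\infty+Q\,\pi^*D,
\]
and none of these divisors contains $A$ or $B$. The maps $\rho$ and $\pi$ both have degree $q$ on $A$. On $B$ they have degrees $Q$ and $1$. Therefore
\[
A\cdot(u)_\infty\le2q\delta,\qquad B\cdot(u')_\infty\le2Q\delta .
\]

Since the torsor is non-trivial, $u$ and $u'$ are non-constant. Let $\gamma\ne\gamma'$. The effective divisor $(t-\gamma)_0$ contains $A_\gamma$ but not $A_{\gamma'}$. It is linearly equivalent to $(t)_\infty=\ell^{-1}\varpi^*(u)_\infty$. Hence
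\[
A_\gamma\cdot A_{\gamma'}\le\ell^{-1}A\cdot(u)_\infty\le2q\delta/\ell .
\]
We have $\sum_{\gamma,\gamma'}A_\gamma\cdot A_{\gamma'}=\ell A^2$. The numbers $1-\operatorname{Re}\big(\varepsilon(\gamma)\overline{\varepsilon(\gamma')}\big)$ are non-negative, vanish for $\gamma=\gamma'$, and have sum $\ell^2$. It follows that
\[
-\langle\mathbf A,\mathbf A\rangle=-\ell A^2+\sum_{\gamma\ne\gamma'}\Big(1-\operatorname{Re}\big(\varepsilon(\gamma)\overline{\varepsilon(\gamma')}\big)\Big)A_\gamma\cdot A_{\gamma'}\le\ell\,(-A^2+2q\delta).
\]

For $\mathbf B$ we gain a factor $q$. Indeed, $u'$ is a $q$-th power, so $u'-1$, resp.~$u'$, vanishes to order at least $q$ along $B$. This function equals $\prod_\gamma(t'-\gamma)$. Hence $(t'-\gamma)_0\ge qB_\gamma$, and
\[
B_\gamma\cdot B_{\gamma'}\le(q\ell)^{-1}B\cdot(u')_\infty\le2q^{n-1}\delta/\ell .
\]
As before, we get $-\langle\mathbf B,\mathbf B\rangle\le\ell(-B^2+2q^{n-1}\delta)$. It remains to insert the values of $A^2$ and $B^2$ from Proposition~\ref{prop-hecke}(5).
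\end{proof}

Combining \eqref{CS} with the two lemmas, we obtain
\[
|\Sigma(\chi,f_C)|\le q^{n/2-1}\big((q-1)w+2q\delta\big)+4\delta\le(2\delta+w)\sqrt Q+4\delta .
\]
Theorem~\ref{thm-surface} is proved.\qed

\section{Proof of Theorem~\ref{thm-extend}}\label{s:extend}

We replace $Z$ by a resolution which is an isomorphism near $C$. Then $C$ is nef and $C^2>0$. Let $K$ be a canonical divisor of $Z$.

\subsection{A destabilizing subsheaf}
The line bundle $f^*\CO(1)$ on $C$ is generated by two sections with quotient $f$. Let
\[
\CE=\ker\big(\CO_Z^2\to f^*\CO(1)\big).
\]
This is a vector bundle of rank two, with $\det\CE=\CO(-C)$ and $c_2(\CE)=d$. Let $\CE_e\subset\CO_Z^2$ be its pullback under the $e$-th power of the absolute Frobenius. It has determinant $\CO(-p^eC)$, and $c_2(\CE_e)=p^{2e}d$.

\begin{lemma}\label{lem-unstable}
For large $e$ there is a non-zero map $\CO(-M)\to\CE_e$ with $2M\cdot C<p^eC^2$.
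\end{lemma}

\begin{proof}
Let $j=\lfloor p^e/2\rfloor$. By the Riemann--Roch theorem, the Euler characteristic of $\CE_e(jC)$ is $p^{2e}(C^2-4d)/4+O(1)$. We apply Serre duality, noting that $\CE_e^\vee\cong\CE_e(p^eC)$. It shows that $h^0(\CE_e(M_0))$ is at least a positive constant times $p^{2e}$, either for $M_0=jC$ or for $M_0=(p^e-j)C+K$.

The bundle $\CE|_C$ is an extension of two line bundles. So for fixed $i$, the space of sections of $\CE_e(M_0-iC)|_C$ has dimension $O(p^e)$. Hence for fixed $i$ and large $e$, the bundle $\CE_e(M_0-iC)$ has a non-zero section. Choose $i>1+|K\cdot C|$ and $M=M_0-iC$.
\end{proof}

Let $e\ge0$ be minimal such that a map as in the lemma exists. Since $C$ is nef, we may assume that its image is saturated. We obtain an exact sequence
\[
0\to\CO(-M)\to\CE_e\to\mathcal I\otimes\CO(M-p^eC)\to0,
\]
where $\mathcal I$ is the ideal of a finite subscheme. The map $\CO(-M)\to\CO_Z^2$ is given by two sections $\sigma_0,\sigma_1$ of $\CO(M)$, not both zero. Hence $\mu=p^{-e}M\cdot C$ satisfies $0\le\mu<C^2/2$.

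\subsection{Bounds for $\mu$ and $e$}
Comparing second Chern classes gives $p^{2e}d\ge M\cdot(p^eC-M)$. The Hodge index theorem gives $M^2\le(M\cdot C)^2/C^2$. Together these yield
\[
d\ge\mu\,(1-\mu/C^2).
\]
We deduce first that $\mu\le2d\le C^2/4$, and then that
\begin{equation}\label{mu}
\mu\le4d/3\le C^2/6 .
\end{equation}

We claim that $p^e\le5$. We may assume $e\ge1$. The canonical connection on the Frobenius pullback $\CE_e$ induces an $\CO_Z$-linear map
\[
\CO(-M)\to\CO(M-p^eC)\otimes\Omega^1_Z .
\]
If this map were zero, then $\CO(-M)$ would be the pullback of an invertible subsheaf of $\CE_{e-1}$, by Cartier descent \cite[Thm.~5.1]{Ka}. This would contradict the minimality of $e$.

Dividing by the largest possible power of the equation of $C$, we obtain a map
\[
\CO(p^eC-2M+iC)\to\Omega^1_Z,\qquad i\ge0,
\]
whose restriction to $C$ is non-zero. By \eqref{mu}, its source has degree at least $\frac23p^eC^2$ on $C$. The conormal bundle of $C$ has negative degree, so the induced map to $\Omega^1_C$ is non-zero. With Proposition~\ref{prop-curve}(3) we get
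\[
\tfrac23\,p^eC^2\le2g-2<4C^2,
\]
which proves the claim.

\subsection{The extension}
Let $\xi$ be a uniformizer of the discrete valuation ring $\CO_{Z,C}$, and let $f_1\in\CO_{Z,C}^\times$ lift $f$. Since $(\sigma_0,\sigma_1)$ is a section of $\CE_e(M)$, we have
\[
\sigma_0+\sigma_1f_1^{p^e}\equiv0\pmod{\xi^{p^e}} .
\]
Let $i$ be the smaller of the orders of $\sigma_0$ and $\sigma_1$ along $C$. Then $iC^2\le M\cdot C$, so $i<p^e$. The congruence now shows that both orders equal $i$, and that $\tilde f=-\sigma_0/\sigma_1$ restricts to $f^{p^e}$. Finally,
\[
C\cdot(\tilde f)_\infty\le M\cdot C=p^e\mu\le20d/3<7d .
\]
Theorem~\ref{thm-extend} is proved.\qed

\section{Proof of Theorem~\ref{Main1}}\label{s:final1}

Let $d=\deg f$. Since $f$ maps $S$ to $\BP^1(\BF_Q)$, we have $N\le(Q+1)d$. As $Q+1\le(q+1)(s-1)$, this gives $w\le(q+1)d$, and hence the second inequality of the theorem.

We turn to the first inequality. If $d>C^2/8$, then Proposition~\ref{prop-curve}(3) gives
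\[
|\Sigma(\chi,f)|\le N\le(q+1)C^2<8(q+1)d\le24d\sqrt Q .
\]
If $d\le C^2/8$, choose $e$ and $\tilde f$ as in Theorem~\ref{thm-extend}, and define the character $\chi'$ by $\chi'(z^{p^e})=\chi(z)$. The pairs $(\chi,f)$ and $(\chi',f^{p^e})$ have the same summands and isomorphic coverings. So Theorem~\ref{thm-surface} applies to $\chi'$ and $\tilde f$, with $\delta\le7d$. It gives
\[
|\Sigma(\chi,f)|\le(14d+w)\sqrt Q+28d\le(24d+w)\sqrt Q ,
\]
where we used $Q\ge8$.\qed

\part{Functions of small degree}

\section{Modular forms of weight $2n$}\label{s:forms}

We construct sections on $X_{n-1}$ and restrict them to $C$. In place of a vanishing theorem we use the regularity of Frobenius direct images, an argument of Keeler \cite{Ke}.

\begin{proposition}\label{prop-forms}
We have $h^0(C,\omega^{2n})\ge c(q,n)N$.
\end{proposition}

\begin{proof}
Let $X=X_{n-1}$, let $\CK$ be its canonical sheaf, and let $v$ be the top self-intersection number of $\omega$ on $X$. Since $\omega$ is ample and globally generated, there is a finite morphism $\vartheta\colon X\to\BP^{n-1}$ of degree $v$ with $\vartheta^*\CO(1)=\omega$.

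Let $\CK_e$ be the direct image of $\CK$ under the $e$-th power of the absolute Frobenius, and let $\CG=\vartheta_*\CK_e$. For large $e$, Serre vanishing gives
\[
H^i(\BP^{n-1},\CG(n-i))=H^i(X,\CK\otimes\omega^{p^e(n-i)})=0\qquad(1\le i\le n-1).
\]
So $\CG(n)$ is globally generated, by Castelnuovo--Mumford regularity \cite[Lecture~14]{Mu66}. The iterated Cartier operator $\CK_e\to\CK$ is surjective on the smooth locus of $X$. Therefore the sheaf $(\vartheta_*\CK)(n)$, which has rank $v$, is generically generated by its global sections. By Lemma~\ref{lem-can} we have $\CK\subset\omega^n$. Hence
\[
h^0(X,\omega^{2n})\ge h^0(X,\CK\otimes\omega^n)\ge v .
\]

Now let $2\le r\le n-1$. By Section~\ref{ss:var} and normality, a section of $\omega^j$ on $X_r$ which vanishes on $X_{r-1}$ is divisible by $a_{n-r}$. Thus
\[
h^0(X_r,\omega^j)\le h^0(X_{r-1},\omega^j)+h^0(X_r,\omega^{j-(q^{n-r}-1)}).
\]
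These dimensions vanish in negative weight, and multiplication by some $E_v$ shows that they are non-decreasing in the weight. It follows that
\[
h^0(X_r,\omega^{2n})\le(2n+1)\,h^0(X_{r-1},\omega^{2n}).
\]
We conclude that $h^0(X_1,\omega^{2n})\ge(2n+1)^{2-n}v$.

On the other hand, $\omega$ has degree $v\prod_{i=1}^{n-2}(q^i-1)$ on $X_1$. The group $\Aut(V)$ preserves $\omega$ and permutes the components of $X_1$ transitively. We divide by the number of components and use $N=(q^{n-1}-1)w$.
\end{proof}

\section{Proof of Theorem~\ref{Main2} and Corollary~\ref{Main3}}\label{s:final2}

The bundle $\omega^{2n}$ on $C$ is defined over $\BF_Q$ and has degree $2nw$. Let $D_m$ be the divisor of a non-zero section defined over $\BF_Q$. Then Theorem~\ref{Main2} follows from Proposition~\ref{prop-forms}.

For Corollary~\ref{Main3}, let $S'=S\setminus\operatorname{supp}D_m$. The assumption $\eta<1$ implies
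\[
\deg D_m<N/2<\#S' .
\]
So evaluation on $S'$ is injective on $L(D_m)$. Let $(c_i)$ be a basis of $\BF_Q$ over $\BF_p$. The map $f\mapsto(\Tr(c_if))_i$ embeds $L(D_m)$ into a sum of $[\BF_Q:\BF_p]$ copies of the trace code. Hence the code has dimension at least $\dim_{\BF_Q}L(D_m)\ge c(q,n)N$.

Let $f\in L(D_m)$ give a non-constant word, and let $\chi=\varepsilon\circ\Tr$ for a non-trivial character $\varepsilon$ of $\BF_p$. Then $(\chi,f)$ is not exceptional, and $\deg f\le2nw$. The set $S_f\setminus S'$ has at most $2nw$ elements. By Theorem~\ref{Main1},
\[
\Big|\sum_{P\in S'}\chi(f(P))\Big|\le(48n+1)w\sqrt Q+2nw\le50nw\sqrt Q=\eta N/2\le\eta\,\#S' .
\]
Corollary~\ref{Main3} is proved.\qed

\end{document}
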